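\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dc}{\mathcal{D}}
\newcommand{\bc}{\mathcal{B}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\uc}{\mathcal{U}}
\newcommand{\st}{\mathcal{S}}
\newcommand{\vect}{\mathrm{Vec}}
\newcommand{\fr}[1]{\langle #1\rangle}

\title{Bond Categories, MPO Intertwiners, \\ and the Fundamental Theorem for Topological PEPS}
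\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fundamental theorem for a class of tensor network states describes how two local tensors that generate the same state must be related. For projected entangled pair states (PEPS) with topological order, gauge transformations are not enough. The \emph{fundamental conjecture of PEPS} proposes matrix product operator (MPO) intertwiners in their place.

We prove two results. (I) The fundamental theorem holds for MPO-injective PEPS, in their description by fusion categories, even if injectivity holds only after blocking. This class contains all string-net and $G$-injective PEPS. Two such tensors generate a common nonzero state on one rectangle of constant size, with any boundary conditions, if and only if they are related by a scalar and an invertible MPO intertwiner. (II) For unrestricted tensors the conjecture is false. We give a one-parameter family of tensors that generate the same state on every torus, but for which every MPO intertwiner between generic members annihilates a configuration of that state. As corollaries of (I), an MPO-injective state determines its fusion category, and each of its on-site symmetries is implemented by an MPO on the bonds.
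\end{abstract}

\section{Introduction}
Let $A^1,\ldots,A^d$ and $B^1,\ldots,B^d$ be two lists of matrices, each spanning a full matrix algebra. Suppose that $\tr(A^{h_1}\cdots A^{h_n})=\tr(B^{h_1}\cdots B^{h_n})$ for a single length $n\geq 3$ and all $h_1,\ldots,h_n$. Then $B^h=\lambda TA^hT^{-1}$ for a scalar $\lambda$ and an invertible $T$. This is the simplest form of the fundamental theorem of matrix product states. What takes the place of $T$ when the ring of matrices becomes a two-dimensional grid of tensors?

\paragraph{PEPS and Fundamental Theorems.}
A PEPS is obtained by placing a copy of one tensor at each vertex of a square grid and contracting along the edges, which are called \emph{bonds}. A change of basis on the bonds, or \emph{gauge transformation}, does not change the state. Converses to this statement turn global properties of a state into local properties of its tensor, and they underlie the classification of phases by tensor networks \cite{review}. No computable criterion applies to all tensors, since it is undecidable whether two of them generate the same state on every torus \cite{scarpa}.

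Converses are known for injective tensors and for \emph{normal} tensors, which become injective after blocking \cite{injective,normal}. They are also known for semi-injective states \cite{semi}. None of these classes describes topological order. Garre-Rubio \cite[Theorem 2.1]{thesis} treats two tensors that are $G$-injective for the same finite group $G$ and agree at every system size. Acuaviva et al.\ \cite{canonical} treat arbitrary tensors, but assume agreement on all contraction graphs rather than on grids. Delcamp and Kj{\ae}r \cite{higher} assume agreement on all patches, with cyclic and cocyclic boundary vectors.

\paragraph{Topological Order and MPO Intertwiners.}
Topologically ordered PEPS are described by \emph{MPO-injective} tensors \cite{ginj,mpoinj,anyons,hopf}. These are injective only on the part of the bond space fixed by an algebra of matrix product operators. Lootens et al.\ \cite{lootens} showed that every module category over a spherical fusion category gives a PEPS representation of the same string-net model. The representations need not be gauge equivalent, and can have different bond dimensions. They are related by an \emph{MPO intertwiner}: a line of auxiliary tensors that can be pulled through the grid, and that turns each copy of one tensor into a copy of the other as it passes.

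The expectation that this is the general relation between representations of one state is called the \emph{fundamental conjecture of PEPS} in \cite[Section 4.3]{houches}. It has been open even in the setting where intertwiners were found. As Delcamp and Kj{\ae}r \cite{higher} note, no general fundamental theorem was known for MPO-injective PEPS.

\paragraph{Our Results.}
We prove the conjecture for MPO-injective tensors and refute it in general. The positive result holds for the larger class of \emph{MPO-normal} tensors of order $k$ (Definition~\ref{def:normal}), for which injectivity is required only on a $k\times k$ block. It assumes no unitarity and no relation between the symmetries of the two tensors.

\begin{theorem*}[first main theorem, Theorem~\ref{thm:main1}]
Let $A$ and $B$ be MPO-normal of order $k$, and fix a rectangle with both sides at least $7k$. Then $A$ and $B$ generate a common nonzero state on this rectangle, with some boundary conditions, if and only if there is an invertible MPO intertwiner from $A$ to $\lambda B$ for some $\lambda\neq0$. If $A$ and $B$ generate the same state on every torus, then one can take $\lambda=1$.
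\end{theorem*}

The proof has three steps. First we show that every nonzero patch of the network can be completed to one with nonzero amplitude. Equality of states then forces the patches of $A$ and $B$ to satisfy the same linear relations. This passage from nonvanishing to equality of relations is the \emph{covanishing} argument of Cai and Young \cite[Section 4]{caiyoung}. Here all completions must fit inside one square grid.

Second, we recover from these relations all morphisms that can be inserted on a path of bonds. They form a monoidal category, the \emph{bond category}. This step extends the recovery of the matrix algebra on a single bond in \cite{normal}.

Third, $A$ and $B$ are now two representations of one category, and we take their tensor product over it. This is the usual coend of two fiber functors \cite{tannaka,schauenburg}. It gives an intertwiner of infinite bond dimension, which we show to be periodic and fold into a finite one.

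\begin{theorem*}[second main theorem, Theorem~\ref{thm:main2}]
There are tensors $A_\zeta$, for $\zeta\in\cc^\times$, of bond dimension at most $19$ that all generate the same nonzero state on every torus. If $\zeta'/\zeta$ is not a root of unity, then no nondegenerate MPO intertwiner relates $A_\zeta$ to $A_{\zeta'}$, even after rescaling and blocking.
\end{theorem*}

Some nondegeneracy condition is needed to give the conjecture content, because the zero MPO can always be pulled through. We require only that the intertwiner not annihilate a configuration that occurs in the state. In Section~\ref{sec:corollaries} we apply the first main theorem to symmetries and to the uniqueness of the underlying fusion category.

\section{Background and Preliminaries}
All vector spaces are complex and finite-dimensional unless we say otherwise.

\subsection{Tensors, States, and Intertwiners}
Fix a space $H$, the dual of the physical space at one vertex.

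\begin{definition}[PEPS tensor]
A \emph{tensor} $A$ consists of a horizontal bond space $V_X$, a vertical bond space $V_Y$, and a linear map
\[
H\longrightarrow \Hom(V_X\otimes V_Y,\,V_Y\otimes V_X),\qquad h\longmapsto A^h .
\]
The inputs of $A^h$ are its left and bottom legs. The outputs are its top and right legs.
\end{definition}

We describe patches of the grid by words, as in \cite{higher}. A word $w$ in the letters $X,Y$ is a path in the dual grid, with $X$ a step down and $Y$ a step to the right. Its \emph{content} $|w|=(p,q)$ counts the two letters, and $V_w$ is the tensor product of the bond spaces it crosses. Write $v\preceq w$ if $w$ is obtained from $v$ by repeatedly replacing a factor $XY$ with $YX$. Each replacement moves the path across one vertex. The least word of content $(p,q)$ is $X^pY^q$, and the greatest is $Y^qX^p$.

For $v\preceq w$, let $H(v,w)$ be the tensor product of one copy of $H$ for each vertex between the two paths. Its elements are \emph{patterns}. Contracting the tensors between the paths sends a pattern $f$ to a map $A(f):V_v\to V_w$. The patterns on a rectangle with $p$ rows and $q$ columns form the space $H_{p,q}=H(X^pY^q,Y^qX^p)$.

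\begin{definition}[$\st_{p,q}$, $\Psi_{p,q}$]
A \emph{state of $A$} on the $p\times q$ rectangle is a functional $f\mapsto\tau(A(f))$ on $H_{p,q}$, where the \emph{boundary condition} $\tau$ is any linear functional. These states form a space $\st_{p,q}(A)$. The \emph{torus state} $\Psi_{p,q}(A)\in\st_{p,q}(A)$ is obtained by contracting opposite sides.
\end{definition}

Thus $\st_{p,q}(A)$ is the annihilator of the kernel of $f\mapsto A(f)$. It is the local ground space used to define the parent Hamiltonian.

\begin{definition}[MPO intertwiner]
Let $B$ be a second tensor, with bond spaces $V'_X,V'_Y$. Given a space $W$ and maps $O_Z:V_Z\otimes W\to W\otimes V'_Z$ for $Z=X,Y$, define $O_w$ for all words by $O_{vw}=(O_v\otimes1)(1\otimes O_w)$. This is an \emph{MPO intertwiner from $A$ to $B$} if
\begin{equation}\label{eq:pull}
O_{YX}(A^h\otimes 1_W)=(1_W\otimes B^h)\,O_{XY}\qquad\text{for all }h\in H.
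\end{equation}
\end{definition}

Applying \eqref{eq:pull} at one vertex after another gives
\begin{equation}\label{eq:pullall}
O_w(A(f)\otimes 1_W)=(1_W\otimes B(f))\,O_v\qquad\text{for all }f\in H(v,w).
\end{equation}
The intertwiner \emph{annihilates} $f$ if both sides of \eqref{eq:pullall} vanish. It is \emph{nondegenerate} if it annihilates no $f\in H_{p,q}$ with $\Psi_{p,q}(A)(f)\neq0$. We read the fundamental conjecture as follows: if $\Psi_{p,q}(A)=\Psi_{p,q}(B)$ for all $p,q$, then there is a nondegenerate MPO intertwiner from $A$ to $B$.

\subsection{MPO-Normal Tensors}
We refer to \cite{egno} for tensor categories. A \emph{multifusion category} is a semisimple rigid $\cc$-linear monoidal category with finite-dimensional morphism spaces and finitely many simple objects. Its unit $\mathbf1$ need not be simple. We take such categories to be strict and write $cd$ for $c\otimes d$. Left and right duals are isomorphic as objects, and we write $c^\vee$ for both. Evaluation and coevaluation maps give bijections such as $\Hom(d,ce)\cong\Hom(c^\vee d,e)$, which we call \emph{bending} a leg.

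For finite sets $I,J$, an $(I,J)$-graded space is a space $V=\bigoplus_{i,j}V_{ij}$. The indices label the faces on the two sides of a bond. The \emph{matched product} of graded spaces is
\[
(V\cdot W)_{il}=\bigoplus_jV_{ij}\otimes W_{jl}\ \subset\ V\otimes W .
\]
We extend a map on $V\cdot W$ to $V\otimes W$ by zero on the unmatched summands. The $(I,I)$-graded spaces form a monoidal category $\vect_I$ under this product.

\begin{definition}[MPO-normal, MPO-injective]\label{def:normal}
A tensor $A$ is \emph{MPO-normal of order $k$} if there are
\begin{itemize}[nosep]
\item a multifusion category $\dc=\bigoplus_\gamma\dc_\gamma$, graded by a finite abelian group,
\item a nonempty finite set $I$ and a faithful linear monoidal functor $F:\dc\to\vect_I$, and
\item homogeneous objects $X,Y$ of $\dc$ and a linear map $H\to\Hom(XY,YX)$, $h\mapsto a^h$,
\end{itemize}
such that $V_X=F(X)$, $V_Y=F(Y)$, $A^h=F(a^h)$, and the following hold.
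\begin{enumerate}[label=(N\arabic*),nosep]
\item For all $i,j\in I$, some $c\in\dc_0$ has $F(c)_{ij}\neq0$.
\item $X^k$ and $Y^k$ lie in $\dc_0$, and each contains every simple object of $\dc_0$.
\item The $k\times k$ arrays of morphisms $a^h$ span $\Hom(X^kY^k,Y^kX^k)$.
\end{enumerate}
If $k=1$, then $A$ is \emph{MPO-injective}.
\end{definition}

The grading is trivial in the examples below. We allow it in order to cover tensors whose bonds lie in a nontrivial degree.

\begin{example}
\begin{enumerate}[label=(\alph*),nosep]
\item With $\dc=\vect$ and $|I|=1$ we obtain the normal tensors.
\item With $\dc=\Rep G$, $k=1$ and $F$ the forgetful functor we obtain the $G$-injective tensors of \cite[Definition 5.1]{ginj}. Condition (N2) says that the bond representations are semi-regular.
\item Let $\dc$ be a spherical fusion category, and let the $m_i$, $i\in I$, be the simple objects of an indecomposable semisimple module category. Put $F(c)_{ij}=\Hom(m_i,c\triangleright m_j)$. Let $X=Y$ be the sum of the simple objects of $\dc$, and let $H=\Hom(XY,YX)$. This is the string-net tensor of \cite{lootens} with two trivalent vertices merged, up to the placement of quantum dimension factors.
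\item With $\dc=\vect_I$, $k=1$ and $F$ the identity we obtain the $2$-injective tensors of \cite{higher}.
\end{enumerate}
\end{example}

In general $F$ encodes a module category, and the MPO symmetries of $A$ are labelled by the dual category \cite{lootens}. We take this categorical form of MPO-injectivity as our definition, and do not derive it from the diagrammatic axioms of \cite{mpoinj}. See \cite{hopf} for the parallel description by weak Hopf algebras.

We identify a word with the corresponding object of $\dc$. A pattern $f\in H(v,w)$ evaluates to a morphism $a(f):v\to w$. On a rectangle the tensors force all face labels to match, so $A(f)=F(a(f))$. As $F$ is faithful,
\begin{equation}\label{eq:kernel}
A(f)=0\iff a(f)=0\qquad\text{for }f\in H_{p,q}.
\end{equation}
We write $\dc',J,F',b$ for the data of a second MPO-normal tensor $B$.

\begin{definition}[Invertible intertwiner]
An MPO intertwiner between MPO-normal tensors is \emph{invertible} if $W$ is an $(I,J)$-graded space with no zero row and no zero column, and each $O_Z$ is a graded isomorphism $V_Z\cdot W\to W\cdot V'_Z$.
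\end{definition}

An invertible intertwiner annihilates $f\in H_{p,q}$ if and only if $A(f)=0$, and also if and only if $B(f)=0$. In particular it is nondegenerate.

Call an object \emph{saturated} if it is nonzero and homogeneous and contains every simple object of its degree. If $P$ is saturated, then the identity of any object of the same degree is a sum of morphisms that factor through $P$.

\begin{lemma}\label{lem:sat}
Let $A$ be MPO-normal of order $k$, and let $P,Q\in\dc$ be saturated.
\begin{enumerate}[label=(\arabic*),nosep]
\item $P^\vee$ is saturated, and $F(P)_{ij}\neq0$ for all $i,j$.
\item $PcQ$ is saturated for every nonzero homogeneous $c$.
\item Every word with a factor $X^k$ or $Y^k$ is saturated.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Duality is a bijection between the simple objects of opposite degrees. Given $i,j$, (N1) provides $c,d\in\dc_0$ with $F(cPd)_{ij}\neq0$, and every simple summand of $cPd$ occurs in $P$.

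(2) Let $d$ be simple of the same degree as $PcQ$. By (1), $dQ^\vee c^\vee$ is nonzero, and it has the degree of $P$. So $\Hom(d,PcQ)\cong\Hom(dQ^\vee c^\vee,P)\neq0$.

(3) Let $Z$ be a letter, and let $d$ be simple of the same degree as $ZP$. By (1) we have $(Z^\vee)^kd\neq0$, so $Z^\vee d\neq0$. Hence $\Hom(d,ZP)\cong\Hom(Z^\vee d,P)\neq0$. Also $ZP\neq0$ by (1). So $ZP$ is saturated, and so is $PZ$ by the same argument. Now use induction, starting from (N2).
\end{proof}

\begin{lemma}\label{lem:ss}
Let $P,Q,c,d$ be objects of the same degree.
\begin{enumerate}[label=(\arabic*),nosep]
\item If $c$ is saturated, then composition $\Hom(c,Q)\otimes_{\End(c)}\Hom(P,c)\to\Hom(P,Q)$ is bijective.
\item Let $P,Q$ be saturated. Suppose that linear maps $\alpha:\Hom(P,c)\to\Hom(P,d)$ and $\beta:\Hom(d,Q)\to\Hom(c,Q)$ satisfy $m\circ\alpha(\ell)=\beta(m)\circ\ell$ for all $\ell,m$. Then there is a unique $u:c\to d$ with $\alpha(\ell)=u\ell$ for all $\ell$.
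\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $1_Q=\sum_im_i\sigma_i$ with $\sigma_i:Q\to c$. Then $t\mapsto\sum_im_i\otimes\sigma_it$ is an inverse.

(2) Write $1_c=\sum_i\ell_i\sigma_i$ with $\ell_i:P\to c$. The only candidate is $u=\sum_i\alpha(\ell_i)\sigma_i$. It satisfies $mu=\beta(m)$, so $m\alpha(\ell)=mu\ell$ for all $m$. Since $Q$ is saturated, $\alpha(\ell)=u\ell$.
\end{proof}

\section{Frames and Nonvanishing}
In this section $A$ is MPO-normal of order $k$. Put
\[
E_{p,q}=\Hom(X^pY^q,Y^qX^p),\qquad K_{p,q}=\ker(a:H_{p,q}\to E_{p,q}).
\]
We use two symmetries of Definition~\ref{def:normal}. Reversing the tensor product and exchanging $X$ with $Y$ interchanges rows and columns. Reversing both the tensor product and all arrows rotates the grid by a half turn.

Call a pair $v\preceq w$ \emph{full} if $a:H(v,w)\to\Hom(v,w)$ is onto. For a word $w$ of content $(p,q)$, put $w^-=X^{p+k}Y^{q+k}$ and $w^+=Y^{q+k}X^{p+k}$.

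\begin{lemma}\label{lem:full}
Every rectangle with both sides at least $k$ is full. For every word $w$, including the empty word, the pairs $(w^-,Y^kwX^k)$ and $(X^kwY^k,w^+)$ are full.
\end{lemma}
\begin{proof}
Say that a family of morphisms $t_i$ with a common homogeneous target is \emph{covering} if their images span the target. By semisimplicity, every morphism into the target then has the form $\sum_it_i\sigma_i$. Tensoring with identities preserves covering families. Conversely, if $\{1_P\otimes t_i\otimes1_Q\}$ is covering for saturated $P,Q$, then so is $\{t_i\}$, by Lemma~\ref{lem:sat}(2) applied to the joint cokernel.

The family $E_{k,k}$ is covering, because $X^kY^k$ is saturated. By (N3), each of its members is a sum of composites that end with some $1_{Y^{k-1}}\otimes a^h\otimes1_{X^{k-1}}$. Hence $\{a^h\}$ is covering. It follows that
\begin{equation}\label{eq:up}
\text{if $(v,w)$ is full and $w\preceq w_1$, then $(v,w_1)$ is full.}
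\end{equation}

Next suppose that the $p\times k$ rectangle is full, where $p\geq k$. A column $t\in a(H_{p,1})$ becomes a morphism $\widehat t:X^p\to YX^pY^\vee$ when we bend its bottom leg. Bending the bottom legs of $E_{p,k}$ gives all of $\Hom(X^p,Y^kX^p(Y^\vee)^k)$, which is covering because $X^p$ is saturated. Each of these morphisms is a sum of composites that end with some $1\otimes\widehat t\otimes1$. Hence $\{\widehat t\,\}$ is covering. Attaching the column $t$ to a morphism $\sigma:v\to wX^p$ and bending the new bottom leg gives $(1_w\otimes\widehat t\,)\sigma$. Therefore
\begin{equation}\label{eq:column}
\text{if $(v,wX^p)$ is full, then $(vY,wYX^p)$ is full.}
\end{equation}

By (N3) and \eqref{eq:column}, all $k\times q$ rectangles with $q\geq k$ are full. By symmetry so are all $p\times k$ rectangles with $p\geq k$. Then \eqref{eq:column} gives all rectangles with $p,q\geq k$.

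Now let $|w|=(p,q)$ be arbitrary. Start with the $(p+k)\times k$ rectangle and use \eqref{eq:column} to attach $q$ columns of height $k$. This shows that $(w^-,Y^kX^pY^qX^k)$ is full. By \eqref{eq:up}, so is $(w^-,Y^kwX^k)$. A half turn gives the last assertion.
\end{proof}

In particular, a tensor of order $k$ also has order $rk$ for every $r\geq1$. So any two MPO-normal tensors have a common order.

\begin{definition}[Frame]
For a word $w$ of content $(p,q)$, put
\[
\lc_w=\Hom(w^-,Y^kwX^k),\qquad \uc_w=\Hom(X^kwY^k,w^+).
\]
For $\ell\in\lc_w$, $m\in\uc_w$ and $n,s\in E_{k,k}$, define the \emph{frame}
\begin{equation}\label{eq:frame}
\fr{m,n,s,\ell}=(1_{Y^k}\otimes m\otimes1_{X^k})\,(n\otimes1_w\otimes s)\,(1_{X^k}\otimes\ell\otimes1_{Y^k})\ \in\ E_{p+2k,\,q+2k}.
\end{equation}
\end{definition}

A frame divides a rectangle into four regions. The region of $\ell$ lies below the path $w$, and that of $m$ lies above it. The squares $n$ and $s$ occupy the northwest and southeast corners. All four regions are full by Lemma~\ref{lem:full}.

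If $|v|=|w|$ and $u:v\to w$ is a morphism, put $u\cdot\ell=(1\otimes u\otimes1)\ell$ for $\ell\in\lc_v$ and $m\cdot u=m(1\otimes u\otimes1)$ for $m\in\uc_w$. Then
\begin{equation}\label{eq:slide}
\fr{m,n,s,u\cdot\ell}=\fr{m\cdot u,n,s,\ell}.
\end{equation}
Write $\overline X=(X^k)^\vee$ and $\overline Y=(Y^k)^\vee$. Bending the legs on both sides of $w$ gives bijections
\[
\lc_w\to\Hom(\overline Yw^-\overline X,\,w),\quad\ell\mapsto\ell^\sharp,
\qquad\quad
\uc_w\to\Hom(w,\,\overline Xw^+\overline Y),\quad m\mapsto m^\sharp,
\]
with $(u\cdot\ell)^\sharp=u\ell^\sharp$. The objects $\overline Yw^-\overline X$ and $\overline Xw^+\overline Y$ depend only on $|w|$. They are saturated and have the degree of $w$.

\begin{lemma}\label{lem:frame}
Let all words below have content $(p,q)$.
\begin{enumerate}[label=(\arabic*),nosep]
\item Let $\ell_i\in\lc_{w_i}$ and $m_i\in\uc_{w_i}$. If $\sum_i\fr{m_i,n,s,\ell_i}=0$ for all $n,s$, then $\sum_im_i^\sharp\ell_i^\sharp=0$.
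\item Every element of $E_{p+2k,q+2k}$ that factors through $u:v\to w$ is a sum of frames $\fr{m,n,s,u\cdot\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Formula \eqref{eq:frame} still makes sense if the two outward legs of $n$, and the two outward legs of $s$, carry other objects. Let
\[
n_0:\overline YY^k\to\mathbf1\to\overline XX^k,\qquad s_0:X^k\overline X\to\mathbf1\to Y^k\overline Y
\]
be composed of the evaluations and coevaluations used for bending. Then $\fr{m,n_0,s_0,\ell}=m^\sharp\ell^\sharp$.

The objects $X^k,Y^k,\overline X,\overline Y$ are saturated of degree $0$. So the identity of each is a sum of morphisms that factor through any other. Apply this to the four outward legs of $n_0$ and $s_0$. We obtain
\[
m^\sharp\ell^\sharp=\sum_r\beta_r\,\fr{m,n_r,s_r,\ell}\,\alpha_r
\]
with $n_r,s_r\in E_{k,k}$, where $\alpha_r,\beta_r,n_r,s_r$ depend only on $(p,q)$. This proves (1).

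For (2), factor the identities in the other direction. The given morphism becomes a sum of terms
\[
(\beta\otimes1_{w^+}\otimes\beta')\ m^\sharp u\,\ell^\sharp\ (\alpha\otimes1_{v^-}\otimes\alpha'),
\]
with $\alpha:X^k\to\overline Y$, $\alpha':Y^k\to\overline X$, $\beta:\overline X\to Y^k$ and $\beta':\overline Y\to X^k$. Here we use that bending is onto. Such a term equals $\fr{m,n,s,u\cdot\ell}$ for $n=(\beta\otimes1)n_0(\alpha\otimes1)$ and $s=(1\otimes\beta')s_0(1\otimes\alpha')$.
\end{proof}

The next proposition says that any one nonzero state detects all nonzero patches.

\begin{proposition}[Nonvanishing]\label{prop:nonvanishing}
Let $1\leq p\leq P-4k$ and $1\leq q\leq Q-2k$. The $P\times Q$ rectangle has a $p\times q$ subrectangle $R$, depending only on $k,p,q,P,Q$, with the following property. For every nonzero $\psi\in\st_{P,Q}(A)$ and every pattern $f$ on $R$,
\[
a(f)=0\iff\psi(f\otimes e)=0\ \text{ for all }e\in H^{\otimes R^c},
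\]
where $R^c$ is the set of remaining vertices.
\end{proposition}
\begin{proof}
Put $w_0=X^{P-p-3k}Y^{Q-q-2k}$. Let $R$ be the region between the paths $v=X^kX^pY^qw_0$ and $w=X^kY^qX^pw_0$, placed in the middle of a frame. The forward implication is clear.

Suppose that $a(f)\neq0$. By Lemma~\ref{lem:sat}, the image of $u=1_{X^k}\otimes a(f)\otimes1_{w_0}$ is saturated. Hence every element of $E_{P,Q}$ is a sum of morphisms that factor through this image, and so through $u$. By Lemma~\ref{lem:frame}(2), the frames $\fr{m,n,s,u\cdot\ell}$ span $E_{P,Q}$. By Lemma~\ref{lem:full}, each of them equals $a(f\otimes e)$ for some $e$. Finally, $\psi=\tau\circ a$ for a nonzero functional $\tau$ on $E_{P,Q}$, so some $\psi(f\otimes e)$ is nonzero.
\end{proof}

We also need that large relations follow from small ones. This is a form of the intersection property of parent Hamiltonians \cite{ginj,mpoinj}.

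\begin{proposition}\label{prop:local}
If $p,q_1,q_2,q_3\geq k$, then
\[
K_{p,\,q_1+q_2+q_3}=K_{p,\,q_1+q_2}\otimes H_{p,q_3}+H_{p,q_1}\otimes K_{p,\,q_2+q_3}.
\]
The same holds with rows and columns interchanged.
\end{proposition}
\begin{proof}
Let $C=\End(X^p)$. It acts on each $E_{p,q}$ at the left side and at the right side. Bend the top legs of $E_{p,q}$ and the bottom legs of $E_{p,q'}$. Gluing the two rectangles then becomes composition through the saturated object $X^p$. By Lemma~\ref{lem:ss}(1), gluing is an isomorphism $E_{p,q}\otimes_CE_{p,q'}\to E_{p,q+q'}$.

By this and Lemma~\ref{lem:full}, the quotient of $H_{p,q_1+q_2+q_3}$ by the right side of the asserted equation is $E_{p,q_1}\otimes_CE_{p,q_2}\otimes_CE_{p,q_3}$. Gluing twice maps this space isomorphically onto $E_{p,q_1+q_2+q_3}$.
\end{proof}

\section{The Bond Category}
Let $A$ and $B$ be MPO-normal of order $k$. Following \cite{caiyoung}, call them \emph{covanishing} if $a(f)=0\iff b(f)=0$ for every pattern $f$ in every $H(v,w)$.

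\begin{proposition}\label{prop:covanishing}
If $\st_{P,Q}(A)\cap\st_{P,Q}(B)\neq0$ for some $P,Q\geq7k$, then $A$ and $B$ are covanishing.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:nonvanishing} to a common nonzero state. It shows that $A$ and $B$ have the same kernels $K_{p,q}$ for $k\leq p,q\leq3k$. By Proposition~\ref{prop:local} and induction, first on $q$ and then on $p$, they have the same kernels for all $p,q\geq k$.

Now let $f\in H(v,w)$. Suppose that all frames $\fr{m,n,s,a(f)\cdot\ell}$ vanish. Lemma~\ref{lem:frame}(1) gives $m^\sharp a(f)\ell^\sharp=0$ for all $m,\ell$, so $a(f)=0$ by saturation. Together with Lemma~\ref{lem:full}, this shows that $a(f)=0$ if and only if $a(f\otimes e)=0$ for every pattern $e$ on the four regions of the frame. The same holds for $b$. As $f\otimes e$ is a pattern on a rectangle with sides at least $k$, the two conditions agree.
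\end{proof}

Patterns give only some of the morphisms between words. For example, the only endomorphisms they give are scalars. We now show that they determine all the others.

\begin{definition}[$\bc_A$]
The \emph{bond category} $\bc_A$ has the words in $X,Y$ as objects. The space of morphisms $v\to w$ is $\Hom_\dc(v,w)$ if $|v|=|w|$, and is zero otherwise. Composition and tensor product are those of $\dc$. An \emph{isomorphism of bond categories} is a linear strict monoidal isomorphism $\varphi:\bc_A\to\bc_B$ that fixes every word and satisfies $\varphi(a^h)=b^h$ for all $h$.
\end{definition}

\begin{proposition}\label{prop:bond}
If $A$ and $B$ are covanishing, then their bond categories are isomorphic.
\end{proposition}
\begin{proof}
The rule $\theta(a(f))=b(f)$ is a well-defined linear bijection between the morphisms given by patterns. It respects composition and tensor product. By Lemma~\ref{lem:full}, it maps $\lc_w$, $\uc_w$ and $E_{k,k}$ bijectively onto the corresponding spaces for $B$. It also respects frames.

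Let $u:v\to w$ be a morphism with $|v|=|w|$. Apply $\theta$ to \eqref{eq:slide}, and then use Lemma~\ref{lem:frame}(1) for $B$. This gives
\[
\theta(m)^\sharp\circ\theta(u\cdot\ell)^\sharp=\theta(m\cdot u)^\sharp\circ\theta(\ell)^\sharp\qquad\text{for all }\ell\in\lc_v,\ m\in\uc_w .
\]
By Lemma~\ref{lem:ss}(2) in $\dc'$, there is a unique $\varphi(u)\in\Hom_{\dc'}(v,w)$ such that
\begin{equation}\label{eq:phi}
\theta(u\cdot\ell)=\varphi(u)\cdot\theta(\ell)\qquad\text{for all }\ell\in\lc_v .
\end{equation}
Uniqueness shows that $\varphi$ is a linear functor and that $\varphi(a^h)=b^h$. Exchanging $A$ and $B$ gives its inverse.

It remains to prove that $\varphi(1_{w_1}\otimes u\otimes1_{w_2})=1_{w_1}\otimes\varphi(u)\otimes1_{w_2}$ for all words $w_1,w_2$. Let $v_i$ be the least word with the content of $w_i$. Then $v_1Y^k\preceq Y^kw_1$ and $X^kv_2\preceq w_2X^k$, so
\[
(w_1vw_2)^-\ \preceq\ v_1v^-v_2\ \preceq\ v_1Y^kvX^kv_2\ \preceq\ Y^kw_1vw_2X^k .
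\]
Cut the region of $\lc_{w_1vw_2}$ along these paths. Since the region is full, $\lc_{w_1vw_2}$ is spanned by composites
\[
(t_1\otimes1_v\otimes t_2)\,(1_{v_1}\otimes\ell\otimes1_{v_2})\,t_0,
\]
where $\ell\in\lc_v$ and $t_0,t_1,t_2$ are given by patterns. Acting with $1\otimes u\otimes1$ replaces $\ell$ by $u\cdot\ell$ and $1_v$ by $1_w$. Now apply $\theta$ and \eqref{eq:phi}. We find that $1\otimes\varphi(u)\otimes1$ satisfies the equation that defines $\varphi(1\otimes u\otimes1)$.
\end{proof}

\section{The Fundamental Theorem}

\begin{theorem}[first main theorem]\label{thm:main1}
For MPO-normal tensors $A$ and $B$ of order $k$, the following are equivalent.
\begin{enumerate}[label=(\arabic*),nosep]
\item $\st_{p,q}(A)\cap\st_{p,q}(B)\neq0$ for some $p,q\geq7k$.
\item $\st_{p,q}(A)=\st_{p,q}(B)$ for all $p,q\geq1$.
\item The bond categories of $A$ and $B$ are isomorphic.
\item There is an invertible MPO intertwiner from $A$ to $\lambda B$ for some $\lambda\neq0$.
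\end{enumerate}
If $\Psi_{p,q}(A)=\Psi_{p,q}(B)$ for all $p,q$, then these conditions hold, and one can take $\lambda=1$.
\end{theorem}

The remaining work is in $(3)\Rightarrow(4)$. Until the proof of the theorem, we use $\varphi$ to identify $\bc_A$ and $\bc_B$ with a single category $\bc$. It has two monoidal functors, $F:\bc\to\vect_I$ and $F':\bc\to\vect_J$.

\subsection{An Intertwiner of Infinite Bond Dimension}
In this section $g=(p,q)$ always has $p,q\geq k$. Let $\bc_g$ be the full subcategory of words of content $g$. Its \emph{completion} is obtained by adjoining direct sums and images of idempotents. Since $X^pY^q$ is saturated, the completion is equivalent both to a component of $\dc$ and to a component of $\dc'$. Linear functors extend to the completion, and every covariant linear functor to vector spaces has the form $\Hom(d,-)$ there.

Let $\Phi$ be a covariant and $\Theta$ a contravariant linear functor from $\bc_g$ to vector spaces. Their tensor product $\Phi\otimes_g\Theta$ is $\bigoplus_{|v|=g}\Phi(v)\otimes\Theta(v)$ modulo the relations $\Phi(u)x\otimes\xi=x\otimes\Theta(u)\xi$. Write $[x,\xi]$ for the class of $x\otimes\xi$. Completion does not change this space. By semisimplicity and the Yoneda lemma,
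\begin{equation}\label{eq:yoneda}
\Phi\otimes_g\Theta\cong\bigoplus_{c\text{ simple}}\Phi(c)\otimes\Theta(c),
\qquad
\Hom(d,-)\otimes_g\Theta\cong\Theta(d)\ \text{ via }\ [u,\xi]\mapsto\Theta(u)\xi .
\end{equation}

The endomorphisms of the empty word form a commutative semisimple algebra. Fix a minimal idempotent $\varepsilon$ in it. Since $F$ and $F'$ are faithful, we can choose $o\in I$ and $o'\in J$ with $F(\varepsilon)_{oo}=1$ and $F'(\varepsilon)_{o'o'}=1$. Define an $(I,J)$-graded space $W_g$ by
\[
(W_g)_{ij}=F(-)_{io}\otimes_gF'(-)_{jo'}^{\,*}.
\]
For a word $w$, define
\begin{equation}\label{eq:O}
O_w:F(w)\cdot W_g\to W_{g+|w|}\cdot F'(w),\qquad
y\otimes[x,\xi]\mapsto\sum_\eta\,[y\otimes x,\ \eta^*\otimes\xi]\otimes\eta .
\end{equation}
Here $[x,\xi]$ lies in column $j$, the vector $\eta$ runs over a homogeneous basis of column $j$ of $F'(w)$, and $\eta^*$ is the dual basis. The map is well defined because $1_w\otimes u$ is a morphism of $\bc$ whenever $u$ is.

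Formula \eqref{eq:O} gives $O_{vw}=(O_v\otimes1)(1\otimes O_w)$. For a morphism $u:v\to w$ of $\bc$, moving $u\otimes1$ across the bracket gives
\begin{equation}\label{eq:natural}
O_w(F(u)\otimes1)=(1\otimes F'(u))\,O_v .
\end{equation}
For $u=a^h$ this is \eqref{eq:pull}, on the infinite-dimensional space $\bigoplus_gW_g$.

\begin{lemma}\label{lem:bijective}
Every map \eqref{eq:O} is bijective, and $W_{(k,k)}$ has no zero row or column.
\end{lemma}
\begin{proof}
Fix $i,j$, and let $\Phi=F(-)_{io}$ on $\bc_{g+|w|}$. The $(i,j)$ component of $O_w$ is
\[
\Phi(w\otimes-)\otimes_gF'(-)^*_{jo'}\longrightarrow
\bigoplus_{l\in J}\bigl(\Phi\otimes_{g+|w|}F'(-)^*_{lo'}\bigr)\otimes F'(w)_{lj},
\qquad[x,\xi]\mapsto\sum_\eta[x,\eta^*\otimes\xi]\otimes\eta .
\]
This formula is natural in $\Phi$. So we may work in $\dc'$ and assume that $\Phi=\Hom(d,-)$. Bending gives $\Phi(w\otimes-)\cong\Hom(w^\vee d,-)$. By \eqref{eq:yoneda}, the source is $F'(w^\vee d)^*_{jo'}$, with $[x,\xi]$ corresponding to
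\[
\xi\circ(F'(\mathrm{ev})\otimes1)(1\otimes F'(x)).
\]
The target is $\bigoplus_lF'(d)^*_{lo'}\otimes F'(w)_{lj}$, and the image of $[x,\xi]$ is $\sum_\eta(\eta^*\otimes\xi)F'(x)\otimes\eta$. Monoidal functors preserve duality, so $F'(\mathrm{ev})$ is a perfect pairing between $F'(w^\vee)_{jl}$ and $F'(w)_{lj}$. This pairing identifies the source with the target, and it identifies the two expressions just computed. Hence $O_w$ is bijective.

Now let $i\in I$. By Lemma~\ref{lem:sat}(1), some simple summand $c$ of $X^kY^k$ has $F(c)_{io}\neq0$. Then $1_c\otimes\varepsilon\neq0$. Let $\mathbf1_\varepsilon$ be the image of $\varepsilon$ in $\dc'$. We have $\Hom(c^\vee c,\mathbf1_\varepsilon)\cong\Hom(c,c\mathbf1_\varepsilon)\neq0$, so the simple object $\mathbf1_\varepsilon$ is a summand of $c^\vee c$. Thus $F'(c^\vee c)_{o'o'}\neq0$, and $F'(c)_{jo'}\neq0$ for some $j$. By \eqref{eq:yoneda}, $(W_{(k,k)})_{ij}\neq0$. The argument for columns is symmetric.
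\end{proof}

\subsection{Periodicity}
For $Z=X,Y$, use (N2) to choose morphisms $\iota_Z:\mathbf1\to Z^k$ and $\pi_Z:Z^k\to\mathbf1$ in $\dc$ with $\pi_Z\iota_Z=1$. These are not morphisms of $\bc$, but the idempotent $e_Z=\iota_Z\pi_Z$ is.

\begin{lemma}\label{lem:invertible}
The image $z$ of $e_Z$ in $\dc'$ is invertible, and $(\dim F'(z)_{jl})_{j,l}$ is a permutation matrix.
\end{lemma}
\begin{proof}
Computing in $\dc$, we see that $u\mapsto u\otimes e_Z$ maps $\End(Z^k)$ bijectively onto the corner algebra $(1\otimes e_Z)\End(Z^{2k})(1\otimes e_Z)$. This is a statement about $\bc$, so it also holds in $\dc'$. There $Z^k$ contains $\mathbf1$ and every simple $c\in\dc'_0$. Hence
\[
\Hom(\mathbf1,c)\cong\Hom(z,cz)\cong\Hom(zz^\vee,c)
\]
for all such $c$, and $zz^\vee\cong\mathbf1$. The dimension matrix $D$ of $F'(z)$ has nonnegative integer entries and satisfies $DD^\top=1$, so it is a permutation matrix. Thus $F'$ sends the evaluation and coevaluation of $z$ to isomorphisms. Being faithful and exact, $F'$ reflects isomorphisms.
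\end{proof}

Let $r=|J|!$ and $N=rk$. Replace $\iota_Z,\pi_Z,e_Z$ by their $r$th tensor powers, so that $e_Z\in\End(Z^N)$. By Lemma~\ref{lem:invertible}, we can now write
\[
F(e_Z)=\sum_{i\in I}x_{Z,i}\,\chi_{Z,i},\qquad F'(e_Z)=\sum_{j\in J}y_{Z,j}\,\xi_{Z,j}.
\]
Here $x_{Z,i}$ and $\chi_{Z,i}$ are the components of $F(\iota_Z)$ and $F(\pi_Z)$. They are a vector and a covector of degree $(i,i)$, with $\chi_{Z,i}(x_{Z,i})=1$. Likewise $y_{Z,j}$ and $\xi_{Z,j}$ have degree $(j,j)$, with $\xi_{Z,j}(y_{Z,j})=1$.

The morphism $t=(\iota_Y\otimes\iota_X)(\pi_X\otimes\pi_Y)\in E_{N,N}$ belongs to $\bc$. It is an isomorphism from the image of $e_X\otimes e_Y$ to that of $e_Y\otimes e_X$. So there are nonzero scalars $\beta_j$ with
\begin{equation}\label{eq:t}
\begin{aligned}
F(t)&=\sum_i(x_{Y,i}\otimes x_{X,i})(\chi_{X,i}\otimes\chi_{Y,i}),\\
F'(t)&=\sum_j\beta_j\,(y_{Y,j}\otimes y_{X,j})(\xi_{X,j}\otimes\xi_{Y,j}).
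\end{aligned}
\end{equation}
Define
\[
T_Z:W_g\to W_{g+|Z^N|},\qquad[x,\xi]\mapsto[x\otimes x_{Z,o},\ \xi\otimes\xi_{Z,o'}].
\]

\begin{lemma}\label{lem:period}
The maps $T_X,T_Y$ are graded isomorphisms that commute with every $O_w$. They satisfy $T_XT_Y=\beta_{o'}T_YT_X$.
\end{lemma}
\begin{proof}
Consider the functor that sends a word $v$ to the image of $1_v\otimes e_Z$. In $\dc$ it is $v\mapsto v\otimes\mathbf1$. So it gives an equivalence between the completions of $\bc_g$ and $\bc_{g+|Z^N|}$. Under this equivalence, $x\mapsto x\otimes x_{Z,o}$ is a natural isomorphism between the two functors $F(-)_{io}$. Similarly, $\xi\mapsto\xi\otimes\xi_{Z,o'}$ is a natural isomorphism between the two functors $F'(-)^*_{jo'}$. Hence $T_Z$ is well defined and bijective.

It commutes with $O_w$ because $T_Z$ appends factors on the right and $O_w$ appends them on the left. Finally, \eqref{eq:t} gives
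\[
T_XT_Y[x,\xi]=\bigl[F(1\otimes t)(x\otimes x_{X,o}\otimes x_{Y,o}),\ \xi\otimes\xi_{Y,o'}\otimes\xi_{X,o'}\bigr].
\]
Moving $1\otimes t$ across the bracket turns this into $\beta_{o'}T_YT_X[x,\xi]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
$(2)\Rightarrow(1)$ holds because $\st_{7k,7k}(A)\cong E_{7k,7k}^*\neq0$. The implication $(1)\Rightarrow(3)$ is Propositions \ref{prop:covanishing} and \ref{prop:bond}. For $(4)\Rightarrow(2)$, recall that an invertible intertwiner annihilates exactly the kernel of $A$ on $H_{p,q}$, and also exactly the kernel of $B$.

$(3)\Rightarrow(4)$. Choose $\lambda$ with $\lambda^{N^2}\beta_{o'}=1$. Rescale the maps that start from $W_{(p,q)}$ as follows:
\[
\widetilde O_X=O_X,\qquad\widetilde O_Y=\lambda^pO_Y,\qquad\widetilde T_X=\lambda^{Nq}T_X,\qquad\widetilde T_Y=T_Y .
\]
By Lemma~\ref{lem:period} and the choice of $\lambda$, the maps $\widetilde T_X$ and $\widetilde T_Y$ commute. They also commute with $\widetilde O_X$ and $\widetilde O_Y$. The only case to check is $\widetilde T_X$ with $\widetilde O_Y$, where both orders acquire the factor $\lambda^{p+N(q+1)}$.

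We may therefore use $\widetilde T_X$ and $\widetilde T_Y$ to identify $W_g$ with $W_{g'}$ whenever $g\equiv g'\pmod N$. The result is the finite-dimensional space
\[
W=\bigoplus_{k\leq p,q<k+N}W_{(p,q)} .
\]
By Lemma~\ref{lem:bijective}, $W$ has no zero row or column, and each $\widetilde O_Z$ descends to a graded isomorphism $V_Z\cdot W\to W\cdot V'_Z$. Starting from $W_{(p,q)}$ we have $\widetilde O_{XY}=\lambda^pO_{XY}$ and $\widetilde O_{YX}=\lambda^{p+1}O_{YX}$. So \eqref{eq:natural} gives
\[
\widetilde O_{YX}(A^h\otimes1)=(1\otimes\lambda B^h)\,\widetilde O_{XY}.
\]

For the last assertion, suppose that all torus states agree. The morphism $t$ and the formula for $F(t)$ in \eqref{eq:t} are available for every positive multiple $N$ of $k$, without reference to $B$. By Lemma~\ref{lem:full}, $t=a(f)$ for some $f\in H_{N,N}$, and then $\Psi_{N,N}(A)(f)=|I|\neq0$. Taking $N=7k$ gives (1), and hence (3).

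Now return to $N=|J|!\,k$, and tile an $mN\times N$ torus with $m$ copies of the corresponding pattern $f$. By \eqref{eq:t}, the amplitude is $|I|$ for $A$ and $\sum_j\beta_j^m$ for $B$. These agree for all $m\geq1$. Geometric sequences with distinct nonzero ratios are linearly independent, so every $\beta_j$ equals $1$. We can then choose $\lambda=1$.
\end{proof}

The conditions of Theorem~\ref{thm:main1} do not imply that the torus states agree. Two representations of one string-net model can give different ground states on the torus \cite{lootens}. This is why the equivalence is stated for the spaces $\st_{p,q}$.

\section{The Unrestricted Conjecture}
Our counterexample is a sum over flat connections for an infinite group, weighted by a $2$-cocycle that is trivial on every torus. For finite groups, such classes form the Bogomolov multiplier \cite{bogomolov}. Davydov \cite{davydov} used them to construct categorical structures that torus partition functions cannot distinguish. For a surface group there are such classes of infinite order, and we show that a finite bond dimension cannot carry them.

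Let
\[
\Pi=\langle a,b,c,d\mid[a,b][c,d]=1\rangle,\qquad
\widetilde\Pi=\langle a,b,c,d,z\mid z\text{ central},\ [a,b][c,d]=z\rangle .
\]
The kernel of $\widetilde\Pi\to\Pi$ is generated by $z$. This element has infinite order, as one sees by mapping onto the integer Heisenberg group with $c,d\mapsto1$. Choose a lift $\tilde s\in\widetilde\Pi$ of each $s\in\Pi$, using the evident lifts of $1$, the generators and their inverses. Let $S\subset\Pi$ consist of $1$, the generators, the prefixes of the relator, and their inverses. Then $|S|\leq19$.

\begin{definition}[$A_\zeta$]
Let $V_X=V_Y=\cc^S$. Let $H$ have as basis the quadruples $h=(s,t,t',s')\in S^4$ with $st=t's'$. Define $n(h)\in\mathbb Z$ by $\tilde s\,\tilde t=z^{n(h)}\,\tilde t'\tilde s'$, and put
\[
A_\zeta^h=\zeta^{n(h)}\,|t',s'\rangle\langle s,t|\qquad(\zeta\in\cc^\times).
\]
The \emph{vacuum} is the pattern with $(1,1,1,1)$ at every vertex.
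\end{definition}

\begin{theorem}[second main theorem]\label{thm:main2}
For all $p,q$, the state $\Psi_{p,q}(A_\zeta)$ is independent of $\zeta$ and gives the vacuum amplitude $1$.

Let $\lambda\neq0$, and suppose that $\omega=\zeta'/\zeta$ is not a root of unity. Then every MPO intertwiner from $A_\zeta$ to $\lambda A_{\zeta'}$ annihilates the vacuum on all rectangles with $p,q\geq\dim W$. The same holds after both tensors are blocked into squares of any fixed size.
\end{theorem}
\begin{proof}
A basis pattern has zero amplitude on the torus unless its labels agree across every bond. In that case the amplitude is $\zeta^n$, where $n$ is the sum of $n(h)$ over the vertices. Let $x,y\in\widetilde\Pi$ be the products of the lifted labels along the left and bottom sides. Moving a path across one vertex at a time gives $xy=z^nyx$. So the images of $x$ and $y$ commute in $\Pi$. Abelian subgroups of a closed hyperbolic surface group are cyclic. Hence, up to central factors, $x$ and $y$ are powers of one element. They therefore commute, and $n=0$. This proves the first assertion.

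Given an intertwiner, define $L_s,M_s\in\End(W)$ by
\[
L_s=(1\otimes\langle s|)\,O_X\,(|s\rangle\otimes1),\qquad M_s=(1\otimes\langle s|)\,O_Y\,(|s\rangle\otimes1).
\]
The entry of \eqref{eq:pull} from $|s,t\rangle$ to $|t',s'\rangle$ is
\begin{equation}\label{eq:LM}
M_{t'}L_{s'}=\lambda\,\omega^{n(h)}L_sM_t\qquad\text{for }h=(s,t,t',s').
\end{equation}
Write $L=L_1$, $M=M_1$, $Q_s=L_sM$ and $Q=Q_1=LM$. The quadruples formed from $s\cdot1=1\cdot s$ have $n(h)=0$, so
\[
L_sM=LM_s=Q_s,\qquad ML_s=M_sL=\lambda Q_s .
\]
Consequently $MQ_s=\lambda Q_sM$ and $Q_sL=\lambda LQ_s$, and so $Q$ commutes with every $Q_s$.

Suppose that $s,t,st\in S$ and $\tilde s\,\tilde t=z^n\,\widetilde{st}$. Equation \eqref{eq:LM} for $(s,t,st,1)$ gives $L_sM_t=\omega^{-n}Q_{st}$. Hence
\[
Q_sQ_t=\lambda^{-2}ML_sM_tL=\lambda^{-2}\omega^{-n}MQ_{st}L=\omega^{-n}Q_{st}Q .
\]
Let $W_0$ be the image of $Q^{\dim W}$. It is invariant under every $Q_s$, and $Q$ is invertible on it. On $W_0$ put $\rho_s=Q_sQ^{-1}$. Then $\rho_1=1$ and $\rho_s\rho_t=\omega^{-n}\rho_{st}$. In particular $\rho_{s^{-1}}=\rho_s^{-1}$ for each generator $s$. Multiply the eight letters of the relator in order. Every prefix lies in $S$, and the exponents $n$ sum to $1$ because $[a,b][c,d]=z$ in $\widetilde\Pi$. We obtain
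\[
[\rho_a,\rho_b][\rho_c,\rho_d]=\omega^{-1}\cdot1_{W_0}.
\]
Taking determinants gives $\omega^{\dim W_0}=1$. So $W_0=0$, that is, $Q^{\dim W}=0$. Since $ML=\lambda LM$, it follows that $L^pM^q=0$ for $p,q\geq\dim W$.

Now take $f$ in \eqref{eq:pullall} to be the vacuum. The left side vanishes unless all input labels are $1$, and the right side vanishes unless all output labels are $1$. The one remaining entry is $\lambda^{pq}L^pM^q=0$.

For blocked tensors, identify $s$ with the bond label $(s,1,\ldots,1)$. Given $h=(s,t,t',s')$, place $h$ at the northwest vertex of the block. Place $(1,t,t,1)$ on the rest of the first column, $(s',1,1,s')$ on the rest of the first row, and $(1,1,1,1)$ elsewhere. The block then evaluates to $\zeta^{n(h)}|t',s'\rangle\langle s,t|$. So \eqref{eq:LM} still holds, and the proof is unchanged.
\end{proof}

These tensors are already in the minimal canonical form of \cite{canonical}, so passing to that form does not remove the example. Indeed, their reduced density matrices on single legs are diagonal. Those on opposite legs agree, because the maps
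\[
(s,t,t',s')\mapsto(s',t^{-1},t'^{-1},s)\qquad\text{and}\qquad(s,t,t',s')\mapsto(s^{-1},t',t,s'^{-1})
\]
permute the basis of $H$.

\section{Further Consequences}\label{sec:corollaries}

\subsection{Symmetries}
Tensor network descriptions of symmetry-enriched topological order start from on-site symmetries that act on the bonds by MPOs \cite{set}. For MPO-normal tensors, every on-site symmetry is of this kind. Given $U\in\mathrm{GL}(H)$, let $A\circ U$ be the tensor $h\mapsto A^{Uh}$.

\begin{corollary}
Let $A$ be MPO-normal of order $k$, and let $p,q\geq7k$. Suppose that some nonzero $\psi\in\st_{p,q}(A)$ satisfies $\psi\circ U^{\otimes pq}\in\st_{p,q}(A)$. Then there is an invertible MPO intertwiner from $A$ to a nonzero multiple of $A\circ U$.
\end{corollary}
\begin{proof}
The tensor $A\circ U$ is MPO-normal of order $k$, and $\psi\circ U^{\otimes pq}$ is a nonzero state of both tensors.
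\end{proof}

This fails for general tensors. For $|\zeta|=1$, the diagonal operators $U_\zeta h=\zeta^{n(h)}h$ form an on-site $\mathrm U(1)$ symmetry of every torus state of $A_1$, and $A_1\circ U_\zeta=A_\zeta$. By Theorem~\ref{thm:main2}, its elements of infinite order are implemented by no nondegenerate MPO.

\subsection{Uniqueness of the Fusion Category}

\begin{corollary}
If $A$ and $B$ satisfy the conditions of Theorem~\ref{thm:main1}, then $\dc_0$ and $\dc'_0$ are monoidally equivalent.
\end{corollary}
\begin{proof}
For $n\geq1$, the completion of the subcategory of $\bc$ with the single object $X^{nk}$ is equivalent to both $\dc_0$ and $\dc'_0$. This gives equivalences $\Phi_n:\dc_0\to\dc'_0$. Since $\varphi$ is monoidal, it also gives associative natural isomorphisms $\mu:\Phi_m(c)\Phi_n(d)\to\Phi_{m+n}(cd)$. The object $z=\Phi_1(\mathbf1)$ is invertible by Lemma~\ref{lem:invertible}. Hence $\Phi(c)=\Phi_1(c)z^\vee$ is an equivalence, and $\Phi(\mathbf1)\cong\mathbf1$.

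For $n\geq2$, define
\[
\kappa:\ \Phi(c)\Phi_n(d)\cong\Phi(c)\,z\,\Phi_{n-1}(d)\cong\Phi_1(c)\Phi_{n-1}(d)\cong\Phi_n(cd).
\]
Associativity of $\mu$ gives $\mu(\kappa\otimes1)=\kappa(1\otimes\mu)$. So the isomorphisms
\[
\Phi(c)\Phi(c')\Phi_n(d)\xrightarrow{\ \kappa(1\otimes\kappa)\ }\Phi_n(cc'd)\xrightarrow{\ \kappa^{-1}\ }\Phi(cc')\Phi_n(d)
\]
are also compatible with multiplication on the right. For $n=2$ and $d=\mathbf1$, this composite is $\nu_{c,c'}\otimes1$ for a unique natural isomorphism $\nu_{c,c'}$, because $\Phi_2(\mathbf1)\cong z^2$ is invertible. By compatibility, it is $\nu_{c,c'}\otimes1$ for all $n\geq3$ and all $d$.

There are two ways to use $\nu$ to map $\Phi(c)\Phi(c')\Phi(c'')$ to $\Phi(cc'c'')$. Tensor both with the invertible object $\Phi_3(\mathbf1)$ and compose with $\kappa$. Each becomes $\kappa(1\otimes\kappa)(1\otimes1\otimes\kappa)$. So they are equal, and $(\Phi,\nu)$ is monoidal.
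\end{proof}

Thus an MPO-injective state determines its category up to monoidal equivalence, which is finer than the Morita equivalence detected by its anyons. For example, if a $G$-injective and a $G'$-injective tensor share a nonzero state on a $7\times7$ square, then $\Rep G$ and $\Rep G'$ are monoidally equivalent. That is, $G$ and $G'$ are isocategorical in the sense of \cite{isocat}.

\begin{thebibliography}{MGP$^+$18}
\small

\bibitem[AMN$^+$23]{canonical}
A.~Acuaviva, V.~Makam, H.~Nieuwboer, D.~P\'erez-Garc\'ia, F.~Sittner, M.~Walter, and F.~Witteveen.
The minimal canonical form of a tensor network. In \emph{FOCS}, 2023.

\bibitem[BMW$^+$17]{anyons}
N.~Bultinck, M.~Mari\"en, D.~J. Williamson, M.~B. \c{S}ahino\u{g}lu, J.~Haegeman, and F.~Verstraete.
Anyons and matrix product operator algebras. \emph{Ann. Phys.} 378, 2017.

\bibitem[Bog88]{bogomolov}
F.~A. Bogomolov. The Brauer group of quotient spaces by linear group actions. \emph{Math. USSR Izv.} 30, 1988.

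\bibitem[CPSV21]{review}
J.~I. Cirac, D.~P\'erez-Garc\'ia, N.~Schuch, and F.~Verstraete.
Matrix product states and projected entangled pair states: Concepts, symmetries, theorems. \emph{Rev. Mod. Phys.} 93, 2021.

\bibitem[CY25]{caiyoung}
J.-Y. Cai and B.~Young. Vanishing signatures, orbit closure, and the converse of the Holant theorem. arXiv preprint, 2025.

\bibitem[Dav14]{davydov}
A.~Davydov. Bogomolov multiplier, double class-preserving automorphisms, and modular invariants for orbifolds. \emph{J. Math. Phys.} 55, 2014.

\bibitem[DK26]{higher}
C.~Delcamp and B.~Kj{\ae}r. Higher tensor network states in two spatial dimensions: fundamental theorem for open boundary conditions. arXiv:2611.12658.

\bibitem[EG01]{isocat}
P.~Etingof and S.~Gelaki. Isocategorical groups. \emph{Int. Math. Res. Not.}, 2001.

\bibitem[EGNO15]{egno}
P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik. \emph{Tensor Categories}. AMS, 2015.

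\bibitem[Gar19]{thesis}
J.~Garre-Rubio. Symmetries in topological tensor network states: classification, construction and detection. PhD thesis, arXiv:1912.08597.

\bibitem[JS91]{tannaka}
A.~Joyal and R.~Street. An introduction to Tannaka duality and quantum groups. In \emph{Category Theory}, Lecture Notes in Math. 1488. Springer, 1991.

\bibitem[LFH$^+$21]{lootens}
L.~Lootens, J.~Fuchs, J.~Haegeman, C.~Schweigert, and F.~Verstraete.
Matrix product operator symmetries and intertwiners in string-nets with domain walls. \emph{SciPost Phys.} 10, 2021. arXiv:2008.11187.

\bibitem[MGP$^+$18]{normal}
A.~Moln\'ar, J.~Garre-Rubio, D.~P\'erez-Garc\'ia, N.~Schuch, and J.~I. Cirac.
Normal projected entangled pair states generating the same state. \emph{New J. Phys.} 20, 2018. arXiv:1804.04964.

\bibitem[MGSC18]{semi}
A.~Moln\'ar, Y.~Ge, N.~Schuch, and J.~I. Cirac.
A generalization of the injectivity condition for projected entangled pair states. \emph{J. Math. Phys.} 59, 2018.

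\bibitem[MRG$^+$22]{hopf}
A.~Moln\'ar, A.~Ruiz de Alarc\'on, J.~Garre-Rubio, N.~Schuch, J.~I. Cirac, and D.~P\'erez-Garc\'ia.
Matrix product operator algebras I: representations of weak Hopf algebras and projected entangled pair states. arXiv:2204.05940.

\bibitem[PSG$^+$10]{injective}
D.~P\'erez-Garc\'ia, M.~Sanz, C.~E. Gonz\'alez-Guill\'en, M.~M. Wolf, and J.~I. Cirac.
Characterizing symmetries in a projected entangled pair state. \emph{New J. Phys.} 12, 2010.

\bibitem[Sch96]{schauenburg}
P.~Schauenburg. Hopf bi-Galois extensions. \emph{Comm. Algebra} 24, 1996.

\bibitem[SCP10]{ginj}
N.~Schuch, J.~I. Cirac, and D.~P\'erez-Garc\'ia.
PEPS as ground states: degeneracy and topology. \emph{Ann. Phys.} 325, 2010. arXiv:1001.3807.

\bibitem[SMG$^+$20]{scarpa}
G.~Scarpa, A.~Moln\'ar, Y.~Ge, J.~J. Garc\'ia-Ripoll, N.~Schuch, D.~P\'erez-Garc\'ia, and S.~Iblisdir.
Projected entangled pair states: Fundamental analytical and numerical limitations. \emph{Phys. Rev. Lett.} 125, 2020.

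\bibitem[\c{S}WB$^+$21]{mpoinj}
M.~B. \c{S}ahino\u{g}lu, D.~Williamson, N.~Bultinck, M.~Mari\"en, J.~Haegeman, N.~Schuch, and F.~Verstraete.
Characterizing topological order with matrix product operators. \emph{Ann. Henri Poincar\'e} 22, 2021.

\bibitem[VWV25]{houches}
B.~Vancraeynest-De Cuiper, W.~Wiesiolek, and F.~Verstraete.
Les Houches lecture notes on tensor networks. arXiv:2512.24390.

\bibitem[WBV17]{set}
D.~J. Williamson, N.~Bultinck, and F.~Verstraete.
Symmetry-enriched topological order in tensor networks: Defects, gauging and anyon condensation. arXiv:1711.07982.

\end{thebibliography}
\end{document}
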